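\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\title{On the Concentration of Log-Concave Vectors at All Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It was recently shown that the log-Sobolev constant of a log-concave measure is controlled by the subgaussian constant of its marginals. Building on this and on the solution of the KLS conjecture, we remove the subgaussian hypothesis. For every log-concave vector in $\R^n$ and every $p\ge2$, the $L^p$ norm of a centered $1$-Lipschitz function is at most $C\sqrt{\log(e+n/p)}$ times the largest $L^p$ norm of a centered marginal. The logarithm disappears when the moments of order above $p$ grow at most at the Gaussian rate, which yields a dimension-free defective log-Sobolev inequality. It also disappears for the Euclidean norm, with no assumption on the tails.
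\end{abstract}

\section{Introduction and results}

Let $X$ be a random vector in $\R^n$ with law $\mu$. We call $X$ and $\mu$ log-concave if $\mu$ has a density $e^{-V}$ with $V:\R^n\to\R\cup\{+\infty\}$ convex. The log-Sobolev constant $\rho_{LS}(\mu)$ is the least $\rho$ such that
\[
\Ent_\mu(f^2)\le 2\rho^2\int|\nabla f|^2\,d\mu\qquad\text{for all }f\in C_c^\infty(\R^n),
\]
where $\Ent_\mu(g)=\int g\log g\,d\mu-\int g\,d\mu\,\log\int g\,d\mu$. For $\alpha\ge1$ and a real random variable $\xi$, put
\[
\|\xi\|_{\psi_\alpha}=\inf\{t>0:\ \E e^{|\xi/t|^\alpha}\le2\}.
\]
We say that $X$ is \emph{$a$-subgaussian} if $\|\ip{X-\E X}{\theta}\|_{\psi_2}\le a$ for every unit vector $\theta$. Throughout, $C,c,C_1,\dots$ are positive universal constants, and $\lesssim$ and $\simeq$ hide such constants. The letter $G$ denotes a standard Gaussian vector, independent of $X$.

Two problems on the role of linear functions were settled in recent preprints. The first is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}, proved by Song and Zhang \cite{SZ}, by Bizeul, Klartag and Lehec \cite{BKL}, and by Balasubramanian and Kasiviswanathan \cite{BK}. After an affine change of variables, \cite[Theorem 1.1]{BKL} reads as follows.

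\begin{thm}[\cite{SZ,BKL,BK}]\label{thm:KLS}
If $\mu$ is log-concave with covariance matrix $\Sigma$, then every locally Lipschitz $f\in L^2(\mu)$ satisfies
\[
\Var_\mu(f)\le C_0\int\ip{\Sigma\nabla f}{\nabla f}\,d\mu .
\]
\end{thm}

The second is its log-Sobolev analogue, proposed by Bizeul \cite{Biz}. For a $1$-subgaussian log-concave measure, a theorem of Bobkov \cite{Bob} gives $\rho_{LS}\lesssim n^{1/2}$. The main theorem of \cite{Biz} lowers this to $n^{1/4}$, and Li and Zadik \cite{LZ} reached $n^{1/8}$. The conjectured bound is the main result of a preprint of OpenAI.

\begin{thm}[\cite{OAI}]\label{thm:LSI}
If $\mu$ is log-concave and $a$-subgaussian, then $\rho_{LS}(\mu)\le Ca$.
\end{thm}

These theorems describe exponential and Gaussian tails. To treat all tails at once, define for $p\ge2$
\[
\sigma_p=\sup_{|\theta|=1}\|\ip{X-\E X}{\theta}\|_p,
\qquad
R_p=\sup_{F\ 1\text{-Lipschitz}}\|F(X)-\E F(X)\|_p .
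\]
Clearly $\sigma_p\le R_p$. The usual concentration consequences of Theorems \ref{thm:KLS} and \ref{thm:LSI} (see \cite{BGL}) are
\begin{equation}\label{eq:known}
R_p\lesssim p\,\sigma_2
\qquad\text{and}\qquad
R_p\lesssim\sup_{q\ge2}\sqrt{p/q}\;\sigma_q .
\end{equation}
Both would follow from the next statement, which is also a consequence of the infimum convolution conjecture of Lata\l a and Wojtaszczyk \cite{LW}.

\begin{conj}\label{conj}
For every log-concave vector and every $p\ge2$, one has $R_p\le C\sigma_p$.
\end{conj}

Our main result strengthens the second bound in \eqref{eq:known}, and proves Conjecture \ref{conj} up to the square root of a logarithm. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of the covariance matrix, and set $\lambda_k=0$ for $k>n$.

\begin{thm}\label{thm:main}
Let $X$ be a log-concave vector in $\R^n$ and let $p\ge2$. Then
\begin{equation}\label{eq:main1}
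R_p\ \lesssim\ \sup_{q\ge p}\sqrt{p/q}\;\sigma_q ,
\end{equation}
and
\begin{equation}\label{eq:main2}
R_p\ \lesssim\ \sigma_p+\sqrt{p\,\lambda_{\lfloor p\rfloor+1}\log(1+n/p)}\ \lesssim\ \sqrt{\log(e+n/p)}\;\sigma_p .
\end{equation}
\end{thm}

The moments of order below $p$ play no role in \eqref{eq:main1}, and those of order above $p$ play no role in \eqref{eq:main2}. For an isotropic vector, \eqref{eq:main2} gives $R_p\lesssim\sigma_p+\sqrt{p\log(en)}$. An estimate of this shape, with the worst-case value $p$ in place of $\sigma_p$, comes from \cite{Biz2} and is the main tool in \cite{Biz}.

The case of $\psi_\alpha$ marginals with $1<\alpha<2$ was raised in \cite{Biz}, where Lipschitz and linear functions are compared up to a factor $n^{1-1/\alpha}$. We replace $n$ by its logarithm, and obtain a universal constant for every $\alpha\ge2$.

\begin{cor}\label{cor:psi}
Let $X$ be a centered log-concave vector in $\R^n$ with $\|\ip X\theta\|_{\psi_\alpha}\le1$ for every unit vector $\theta$. Then every $1$-Lipschitz function $F$ satisfies
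\[
\|F(X)-\E F(X)\|_{\psi_\alpha}\le
\begin{cases}
C&\text{if }\alpha\ge2,\\
C(\log en)^{1-1/\alpha}&\text{if }1\le\alpha<2.
\end{cases}
\]
In the second case the dimension-free bound $\PP(|F(X)-\E F(X)|\ge t)\le2e^{-ct^\alpha}$ holds for all $t\ge(\log en)^{1/(2-\alpha)}$.
\end{cor}

The estimate \eqref{eq:main1} has a functional counterpart.

\begin{thm}\label{thm:defect}
Let $\mu$ be a centered log-concave measure on $\R^n$. Suppose that for some $a>0$ and $b\ge0$,
\[
\log\int e^{\ip xh}\,d\mu(x)\le b+a^2|h|^2\qquad\text{for all }h\in\R^n .
\]
Then for every $f\in C_c^\infty(\R^n)$,
\[
\Ent_\mu(f^2)\le Ca^2\int|\nabla f|^2\,d\mu+2b\int f^2\,d\mu .
\]
\end{thm}

Theorem \ref{thm:LSI} is the case $b=0$. For large $b$ it only gives the coefficient $Ca^2b$ in front of the energy. That coefficient cannot be improved without a defect, as the box $[-\sqrt b,\sqrt b]\times[-1,1]^{n-1}$ shows.

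The bound \eqref{eq:main2} is derived from a dimension-free inequality. Let $\cN_p$ be the set of seminorms $N$ on $\R^n$ such that $N(x)\le|x|$ for all $x$ and $\E N(G)\le\sqrt p$. Put
\[
\beta_p=\sup_{N\in\cN_p}\E N(X-\E X).
\]

\begin{thm}\label{thm:beta}
For every log-concave vector and every $p\ge2$, one has $R_p\lesssim\sigma_p+\beta_p$.
\end{thm}

Thus, once the marginals are known, it suffices to compare \emph{expectations} of seminorms with their Gaussian values. For the proof, a variational argument produces a log-concave subgaussian measure that dominates $e^{-Cp}\mu$ on a large convex set. We then show that a fixed dilate of this set misses a mass of at most $e^{-p}$.

Next we consider the Euclidean norm, for which Conjecture \ref{conj} holds in a stronger form.

\begin{thm}\label{thm:norm}
Let $X$ be a centered log-concave vector with covariance matrix $\Sigma$, and let $p\ge2$. Then
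\begin{equation}\label{eq:norm1}
\bigl\||X|^2-\E|X|^2\bigr\|_p\lesssim\sqrt{p\,\|\Sigma\|_{op}\Tr\Sigma}+\sigma_p^2 ,
\end{equation}
and
\begin{equation}\label{eq:norm2}
\bigl\||X|-\E|X|\bigr\|_p\lesssim\sigma_p .
\end{equation}
\end{thm}

By \eqref{eq:norm2}, Paouris' inequality $\||X|\|_p\le C\E|X|+C\sigma_p$ \cite{Pao,ALLOPT} holds with the constant $1$ in front of $\E|X|$. For isotropic $X$ we have $\sigma_p\lesssim p$, so \eqref{eq:norm1} gives
\[
\PP\bigl(\bigl||X|^2-n\bigr|\ge\varepsilon n\bigr)\le2\exp\bigl(-c\min(\varepsilon^2n,\sqrt{\varepsilon n})\bigr),\qquad\varepsilon>0 .
\]
Gaussian vectors show that the first term in the minimum is needed, and independent exponential coordinates show the same for the second. For $\varepsilon\le1$, the exponent of Gu\'edon and Milman \cite{GM} is $\varepsilon^3\sqrt n$, and Theorem \ref{thm:KLS} gives $\varepsilon\sqrt n$. The exponent $\varepsilon^2n$ for the \emph{lower} tail is due to Brazitikos and Milman \cite{BrM}. Weak and strong moments are also the subject of the recent preprint \cite{Zha}, which we do not use.

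We close with the limits of this work. Theorems \ref{thm:KLS} and \ref{thm:LSI} are used as black boxes, so we give no new proof of either. We do not prove Conjecture \ref{conj} in full, nor a dimension-free $\psi_\alpha$ bound for $1<\alpha<2$. Theorem \ref{thm:beta} alone cannot yield the conjecture. Indeed, for independent exponential coordinates and $2\le p\le\log n$, a multiple of the $\ell_\infty$ norm shows that $\beta_p\gtrsim\sqrt{p\log n}$, while $\sigma_p\simeq p$.

\subsection*{Organization of the paper}
Section \ref{sec:back} collects preliminary facts. In Section \ref{sec:core} we build the subgaussian measure mentioned above, and prove \eqref{eq:main1} and Theorem \ref{thm:defect}. Section \ref{sec:general} contains the proofs of Theorem \ref{thm:beta}, of \eqref{eq:main2} and of Corollary \ref{cor:psi}. Theorem \ref{thm:norm} is proved in Section \ref{sec:norm}.

\section{Background}\label{sec:back}

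\subsection{Moments and separation}
It is convenient to measure concentration by Gromov's separation distance
\[
D_p(\mu)=\sup\{d(A,B):\ \mu(A)\ge e^{-p},\ \mu(B)\ge e^{-p}\},\qquad p\ge2,
\]
where $d(A,B)=\inf\{|x-y|:x\in A,\ y\in B\}$. From the definition,
\begin{equation}\label{eq:enlarge}
\mu(S)\ge\tfrac12\quad\Longrightarrow\quad\mu\bigl(d(\cdot,S)>D_p\bigr)\le e^{-p}.
\end{equation}

\begin{lem}\label{lem:sep}
We have $D_p\le2eR_p$. Conversely, if $D_q\le rq/p$ for all $q\ge p$, then $R_p\le4r$.
\end{lem}

\begin{proof}
Let $A,B$ have measure at least $e^{-p}$ and let $F=d(\cdot,A)$. Integrating $|F-\E F|^p$ over $A$ gives $\E F\le eR_p$, and integrating over $B$ gives $d(A,B)-\E F\le eR_p$.

For the converse, let $F$ be $1$-Lipschitz with median $m$. By \eqref{eq:enlarge}, $\mu(|F-m|>ur)\le2e^{-pu}$ for $u\ge1$. Hence
\[
\E|F-m|^p\le r^p\Bigl(1+2p\int_1^\infty u^{p-1}e^{-pu}\,du\Bigr)\le r^p(1+2pe^{-p})\le2r^p .
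\]
Replacing $m$ by the mean costs a factor $2$.
\end{proof}

In particular, by Theorem \ref{thm:LSI} and Herbst's argument,
\begin{equation}\label{eq:LSIsep}
\nu\text{ log-concave and $a$-subgaussian}\quad\Longrightarrow\quad D_q(\nu)\lesssim a\sqrt q\quad\text{for all }q\ge2 .
\end{equation}

\subsection{Subgaussian vectors}
Recall that $\|\xi\|_{\psi_\alpha}\simeq\sup_{q\ge2}q^{-1/\alpha}\|\xi\|_q$, uniformly in $\alpha\ge1$. Integrating the tail also shows that, for $p\ge2$,
\begin{equation}\label{eq:tailmoment}
\PP(|\xi|\ge u)\le4e^{p-u^2/a^2}\ \text{ for all }u\ge0
\quad\Longrightarrow\quad
\|\xi\|_q\lesssim a\sqrt q\ \text{ for all }q\ge p .
\end{equation}
We use the following form of Talagrand's comparison theorem. It combines the majorizing measure theorem \cite{Tal} with the tail bound for generic chaining; see \cite[Sections 8.5 and 8.6]{Ver}.

\begin{thm}\label{thm:tal}
Let $S$ be a centered $a$-subgaussian vector, not necessarily log-concave. For every seminorm $N\le|\cdot|$ and every $p\ge1$,
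\[
\|N(S)\|_p\lesssim a\bigl(\E N(G)+\sqrt p\bigr).
\]
\end{thm}

Only the moments of order at least $p$ matter here.

\begin{lem}\label{lem:tal}
Let $X$ be centered, and assume that $\sigma_q\le a\sqrt q$ for all $q\ge p$. Then $\|N(X)\|_p\le C_1a\sqrt p$ for every $N\in\cN_p$.
\end{lem}

\begin{proof}
Let $\varepsilon$ be an independent Bernoulli variable of mean $e^{-p}$, and let $S=\varepsilon X$. For a unit vector $\theta$ and $q\ge2$,
\[
\|\ip S\theta\|_q\le e^{-p/q}\,a\sqrt{\max(p,q)}\le a\sqrt q .
\]
So $S$ is $Ca$-subgaussian. Since $\|N(X)\|_p=e\|N(S)\|_p$, Theorem \ref{thm:tal} gives the result.
\end{proof}

\subsection{Log-concave vectors}
Marginals of log-concave measures are log-concave by Pr\'ekopa's theorem. For nonempty convex sets $A,B$ and $s\in[0,1]$,
\begin{equation}\label{eq:BM}
\mu(sA+(1-s)B)\ge\mu(A)^s\mu(B)^{1-s}.
\end{equation}
The moments of the marginals grow at most linearly: $\sigma_q\le C(q/p)\sigma_p$ for $q\ge p$ (see e.g.\ \cite{GM}). If $X$ is centered and $\sigma_p\le\sqrt p$, Markov's inequality of order $q=cu\sqrt p$ therefore gives
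\begin{equation}\label{eq:borell}
\PP(|\ip X\theta|\ge u)\le e^{p-cu\sqrt p}\qquad(u\ge0,\ |\theta|=1),
\end{equation}
the bound being trivial when $q<p$.

A measure is $t$-strongly log-concave if its density multiplied by $e^{t|x|^2/2}$ is log-concave. By the Bakry--\'Emery criterion \cite{BGL}, such a measure satisfies $\Var(f)\le t^{-1}\E|\nabla f|^2$ and is $Ct^{-1/2}$-subgaussian.

At level $p$, the $p$ directions of largest variance can be discarded.

\begin{lem}\label{lem:top}
Let $X$ be centered, let $k=\min(\lfloor p\rfloor,n)$, and let $P$ be the orthogonal projection onto the span of the first $k$ eigenvectors of the covariance matrix. Then
\[
\||PX|\|_p\le10\sigma_p\qquad\text{and}\qquad p\,\lambda_{\lfloor p\rfloor+1}\le200\sigma_p^2 .
\]
\end{lem}

\begin{proof}
The unit sphere of the range of $P$ has a $\frac12$-net $\Theta$ with at most $5^k$ points. We have $|PX|^p\le2^p\sum_{\theta\in\Theta}|\ip X\theta|^p$, which proves the first bound. The second follows from $k\lambda_{k+1}\le\E|PX|^2$.
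\end{proof}

\section{A subgaussian core and proof of Theorem \ref{thm:defect}}\label{sec:core}

\subsection{A variational construction}
The next proposition is the main step. The minimization in its proof is modelled on the dual problem of an entropic projection, in the sense of Csisz\'ar \cite{Csi}, onto the set of subgaussian measures. Since the constraints are given by convex functions, the resulting weight is log-concave.

\begin{prop}\label{prop:core}
Let $\mu$ be centered and log-concave, and let $p,t\ge2$. Assume that $\beta_p\le\sqrt p$. Then there are a seminorm $N\in\cN_p$ and a $Ct$-subgaussian log-concave probability measure $\nu$ such that
\[
\nu\ge e^{-3t^2p}\mu\qquad\text{on the set }\{N\le t\sqrt p\}.
\]
\end{prop}

\begin{proof}
Put $\ell=t^2p$. For a probability measure $\pi$ on the unit sphere and $y\in\R^n$, let $\|y\|_\pi$ be the $\psi_2$ norm of the function $\theta\mapsto\ip\theta y$ under $\pi$. This is a seminorm in $y$. Set
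\[
\Phi_\pi(y)=\int e^{\ip\theta y^2/(5t)^2}\,d\pi(\theta),\qquad
w_\pi(x)=\E e^{-\ell\Phi_\pi(x+G)},\qquad
Z(\pi)=\int w_\pi\,d\mu .
\]
The function $\Phi_\pi$ is convex, and $\Phi_\pi(y)\le2$ whenever $\|y\|_\pi\le5t$.

\paragraph{Step 1} We bound $w_\pi$ and $Z(\pi)$ from below, for every $\pi$.

Let $m(y)=\int e^{\ip\theta y^2/4}d\pi(\theta)\ge1$. By Jensen's inequality, $\int e^{\ip\theta y^2/(4m)}d\pi\le m^{1/m}\le2$, so $\|y\|_\pi^2\le4m(y)$. As $\E m(G)=\sqrt2$, we get $\E\|G\|_\pi^2\le6$. In particular $\E\|G\|_\pi\le3$ and $\PP(\|G\|_\pi\le4)\ge\frac12$. The seminorm
\[
N_\pi(x)=\min_{x=y+z}\Bigl(\frac{\sqrt p}{3}\|y\|_\pi+|z|\Bigr)
\]
thus belongs to $\cN_p$.

Suppose that $N_\pi(x)\le t\sqrt p$, and write $x=y+z$ with $\|y\|_\pi\le3t$ and $|z|\le t\sqrt p$. For a symmetric set $K$ one has $\PP(z+G\in K)\ge e^{-|z|^2/2}\PP(G\in K)$. Since $3t+4\le5t$, it follows that
\[
\PP(\|x+G\|_\pi\le5t)\ge\PP(\|z+G\|_\pi\le4)\ge\tfrac12e^{-\ell/2}\ge2e^{-\ell}.
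\]
Therefore
\begin{equation}\label{eq:wlower}
w_\pi\ge2e^{-3\ell}\qquad\text{on }\{N_\pi\le t\sqrt p\}.
\end{equation}
This set has $\mu$-measure at least $\frac12$, because $\E N_\pi(X)\le\sqrt p$. Hence $e^{-3\ell}\le Z(\pi)\le1$.

\paragraph{Step 2} We choose $\pi$.

The probability measures on the sphere form a compact metrizable space for weak convergence, and $Z$ is continuous on it by dominated convergence. Let $\pi$ be a minimizer. Write $Y=X+G$, and let $\PP'$ be the probability with density $e^{-\ell\Phi_\pi(Y)}/Z(\pi)$ with respect to $\PP$.

Fix a unit vector $\theta$. For $0<\varepsilon\le1$ put $\pi_\varepsilon=(1-\varepsilon)\pi+\varepsilon\delta_\theta$ and
\[
h_\varepsilon=\varepsilon^{-1}\bigl(e^{-\ell\Phi_\pi}-e^{-\ell\Phi_{\pi_\varepsilon}}\bigr).
\]
Minimality gives $\E h_\varepsilon(Y)\le0$. We have $h_1\ge-1$, and by convexity of the exponential, $h_\varepsilon$ increases to $\ell(\Phi_{\delta_\theta}-\Phi_\pi)e^{-\ell\Phi_\pi}$ as $\varepsilon\downarrow0$. Monotone convergence and then Jensen's inequality yield
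\begin{equation}\label{eq:Ysub}
\E'e^{\ip\theta Y^2/(5t)^2}\le\E'\Phi_\pi(Y)\le\frac1\ell\log\E'e^{\ell\Phi_\pi(Y)}=\frac1\ell\log\frac1{Z(\pi)}\le3 .
\end{equation}

\paragraph{Step 3} We return from $Y$ to $X$.

Under $\PP'$ the pair $(X,G)$ is log-concave. So the law of $X$, which is $\nu=w_\pi\mu/Z(\pi)$, is log-concave. The density of $G$ under $\PP'$ is proportional to
\[
e^{-|g|^2/2}\int e^{-\ell\Phi_\pi(x+g)}\,d\mu(x),
\]
which is $1$-strongly log-concave by Pr\'ekopa's theorem. Thus $G$ is $C$-subgaussian under $\PP'$, while $Y$ is $Ct$-subgaussian by \eqref{eq:Ysub}. By the triangle inequality, $X=Y-G$ is $C't$-subgaussian under $\PP'$. The lower bound on $\nu$, with $N=N_\pi$, follows from \eqref{eq:wlower} and $Z(\pi)\le1$.
\end{proof}

\subsection{Proof of the bound \eqref{eq:main1}}
We now move concentration from $\nu$ to $\mu$ using the density bound, in the spirit of Barthe and Milman \cite{BaM}.

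\begin{prop}\label{prop:high}
Let $\mu$ be log-concave and let $p\ge2$. If $\sigma_q\le a\sqrt q$ for all $q\ge p$, then $D_q\lesssim a\sqrt q$ for all $q\ge p$.
\end{prop}

\begin{proof}
The hypothesis persists when $p$ increases, so it is enough to bound $D_p$. Center $\mu$ and scale it so that $C_1a=1$. By Lemma \ref{lem:tal}, $\|N(X)\|_p\le\sqrt p$ for all $N\in\cN_p$, and in particular $\beta_p\le\sqrt p$.

Take $N$ and $\nu$ from Proposition \ref{prop:core} with $t=2e$. Markov's inequality gives $\mu(N>t\sqrt p)\le t^{-p}\le e^{-p}/2$. Hence $\mu(A)\ge e^{-p}$ implies $\nu(A)\ge\frac12e^{-p-3t^2p}\ge e^{-Cp}$. By \eqref{eq:LSIsep},
\[
D_p(\mu)\le D_{Cp}(\nu)\lesssim\sqrt p .\qedhere
\]
\end{proof}

To obtain \eqref{eq:main1}, take $a=\sup_{q\ge p}\sigma_q/\sqrt q$ and apply Lemma \ref{lem:sep}.

\subsection{Proof of Theorem \ref{thm:defect}}
The hypothesis gives $\PP(|\ip X\theta|\ge u)\le2e^{b-u^2/(4a^2)}$ for unit vectors $\theta$. If $b\le2$, then $\mu$ is $Ca$-subgaussian and Theorem \ref{thm:LSI} applies. Assume that $b>2$. Replacing $X$ by $X+\varepsilon G$ and letting $\varepsilon\to0$ at the end, we may suppose that $V$ is smooth with bounded Hessian.

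By \eqref{eq:tailmoment} and Proposition \ref{prop:high}, $D_q\le C_2a\sqrt q$ for $q\ge b$. Set $T=2C_2^2a^2$. For any set $S$ with $\mu(S)\ge\frac12$, \eqref{eq:enlarge} gives
\begin{equation}\label{eq:expdist}
\int e^{d(x,S)^2/T}\,d\mu(x)\le e^{b/2}+\int_b^\infty\tfrac12e^{q/2}e^{-q}\,dq\le e^b .
\end{equation}
Let $(P_t)$ be the semigroup generated by $\Delta-\nabla V\cdot\nabla$. Since $V$ is convex, Wang's Harnack inequality \cite[Theorem 5.6.1]{BGL} states that
\[
(P_Tg(x))^2\le P_T(g^2)(y)\,e^{|x-y|^2/(2T)} .
\]
If $\int g^2d\mu=1$, the set $S=\{P_T(g^2)\le2\}$ has measure at least $\frac12$. Optimizing over $y\in S$ and using \eqref{eq:expdist}, we get $\int(P_Tg)^4d\mu\le4e^b$.

For a symmetric Markov semigroup, a bound $\|P_T\|_{2\to4}\le M$ implies
\[
\Ent_\mu(f^2)\le4T\int|\nabla f|^2d\mu+4\log M\int f^2d\mu ;
\]
see \cite[Section 5.2]{BGL}. Here $4\log M=b+\log4\le2b$, and the theorem follows. \qed

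\section{General log-concave vectors}\label{sec:general}

\subsection{Proof of Theorem \ref{thm:beta}}
Let $q\ge p$. If $N\in\cN_q$ then $\sqrt{p/q}\,N\in\cN_p$, so $\beta_q\le\sqrt{q/p}\,\beta_p$. Also $\sigma_q\lesssim(q/p)\sigma_p$. By Lemma \ref{lem:sep}, it suffices to prove $D_p\lesssim\sigma_p+\beta_p$ for every $p\ge2$. We therefore assume that $\mu$ is centered with $\sigma_p\le\sqrt p$ and $\beta_p\le\sqrt p$, and we show that $D_p\lesssim\sqrt p$.

Take $N$ and $\nu$ from Proposition \ref{prop:core} with $t=4$, and let $K=\{N\le2\sqrt p\}$. Then
\begin{equation}\label{eq:K}
\mu\le e^{48p}\nu\ \text{ on }2K,\qquad\qquad\mu(sK)\ge1-\frac1{2s}\ \text{ for }s\ge1 .
\end{equation}
For $M\ge1$, let $\mu_M$ be the measure $\mu$ conditioned on $MK$, which is log-concave. We shall see that $\mu_M$ concentrates at scale $\sqrt{Mp}$, whereas the outer half of $MK$ lies at distance of order $M\sqrt p$ from $K$. The constants in Steps 1 and 2 do not depend on $M$.

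\paragraph{Step 1} We bound the marginals on $2K$.

Fix a unit vector $\theta$ and let $K_\theta=K\cap\{|\ip x\theta|\le2\sqrt p\}$. By Chebyshev's inequality $\mu(K_\theta)\ge\frac14$, so $\nu(K_\theta)\ge e^{-49p}$. Since $\nu$ is $C$-subgaussian, this forces $|\int\ip x\theta\,d\nu|\lesssim\sqrt p$. The subgaussian tail of $\nu$ and \eqref{eq:K} now give
\begin{equation}\label{eq:2K}
\mu\bigl(2K\cap\{\ip x\theta\ge u-2\sqrt p\}\bigr)\le e^{Cp-cu^2}\qquad(u\ge0).
\end{equation}

\paragraph{Step 2} We bound the marginals on $MK$.

Let $E=MK\cap\{\ip x\theta\ge u\}$ with $u\ge0$. Then
\[
\frac1ME+\Bigl(1-\frac1M\Bigr)K_\theta\ \subset\ 2K\cap\Bigl\{\ip x\theta\ge\frac uM-2\sqrt p\Bigr\}.
\]
By \eqref{eq:BM} and \eqref{eq:2K}, $\mu(E)^{1/M}\le4e^{Cp-cu^2/M^2}$, and so
\[
\mu(E)\le e^{C'Mp-cu^2/M}.
\]
For a suitable $C''$, this is at most $e^{-cu^2/(2M)}$ whenever $u\ge C''M\sqrt p$. For smaller $u$ we have $\sqrt p\ge u/(C''M)$, and \eqref{eq:borell} gives $\mu(E)\le e^{p-c'u^2/M}$. Applying these bounds to $\pm\theta$, we obtain
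\[
\mu_M(|\ip x\theta|\ge u)\le4e^{p-c''u^2/M}\qquad\text{for all }u\ge0 .
\]
By \eqref{eq:tailmoment}, $\sigma_q(\mu_M)\lesssim\sqrt{Mq}$ for $q\ge p$. Proposition \ref{prop:high} then yields
\begin{equation}\label{eq:muM}
D_q(\mu_M)\le C_3\sqrt{Mq}\qquad(q\ge p).
\end{equation}

\paragraph{Step 3} We show that $MK$ carries almost all the mass.

Fix a universal constant $M\ge4$ with $M-2>C_3\sqrt{5M}$. Since $N$ is $1$-Lipschitz, the distance between $K$ and the shell $MK\setminus\frac M2K$ is at least $(M-2)\sqrt p$, which exceeds $D_{5p}(\mu_M)$. As $\mu_M(K)\ge\frac12$, the shell has $\mu_M$-measure less than $e^{-5p}$.

The function $g(s)=-\log\mu(sK)$ is convex by \eqref{eq:BM}, and the last estimate gives $g(M/2)-g(M)\le2e^{-5p}$. Let $s=Me^{2p}$. By \eqref{eq:K}, $g(s)\le1/s$. Convexity then gives
\[
1-\mu(MK)\le g(M)\le g(s)+\frac{s-M}{M/2}\bigl(g(M/2)-g(M)\bigr)\le\frac{e^{-2p}}4+4e^{-3p}\le\frac{e^{-p}}2 .
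\]
Consequently $\mu(A)\ge e^{-p}$ implies $\mu_M(A)\ge e^{-p}/2\ge e^{-2p}$. By \eqref{eq:muM}, $D_p(\mu)\le D_{2p}(\mu_M)\lesssim\sqrt p$. \qed

\subsection{Expectations of seminorms}
The following estimate is a variant of the comparison of norms due to Eldan and Lehec \cite{EL}. We prove it with the time reversal argument of Lyons and Zheng \cite{LyZ}, which was applied to norms in \cite{NPSS}.

\begin{lem}\label{lem:beta}
Let $X$ be log-concave with covariance matrix $\Sigma$, and let $\lambda=\|\Sigma\|_{op}$. Then
\[
\beta_p^2\lesssim p\lambda\log\Bigl(1+\frac{\Tr\Sigma}{p\lambda}\Bigr).
\]
\end{lem}

\begin{proof}
Adding a small Gaussian vector as before, we may assume that $X$ is centered and that $V$ is smooth with bounded Hessian. Let $(X_t)$ be the stationary solution of $dX_t=\sqrt2\,dB_t-\nabla V(X_t)\,dt$. For $T>0$ consider
\[
\xi_\pm=\pm(X_T-X_0)+\int_0^T\nabla V(X_t)\,dt .
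\]
We have $\xi_+=\sqrt2B_T$. Since the process is reversible, $\xi_-$ has the same law. From $X_T-X_0=(\xi_+-\xi_-)/2$ we deduce that $\E N(X_0-X_T)\le\sqrt{2Tp}$ for every $N\in\cN_p$.

Let $W=\E[X_T\mid X_0]$. By Theorem \ref{thm:KLS} the spectral gap of the process is at least $1/(C_0\lambda)$, so $\E|W|^2\le e^{-2T/(C_0\lambda)}\Tr\Sigma$. By Jensen's inequality,
\[
\E N(X_0)\le\E N(X_0-W)+\E|W|\le\sqrt{2Tp}+e^{-T/(C_0\lambda)}\sqrt{\Tr\Sigma}.
\]
Put $x=\Tr\Sigma/(p\lambda)$ and $T=C_0\lambda\log(1+x)$. The square of the last term is $p\lambda x/(1+x)^2\le p\lambda\log(1+x)$.
\end{proof}

\subsection{Proof of the bound \eqref{eq:main2} and of Corollary \ref{cor:psi}}
Let $X$ be centered, let $P$ be as in Lemma \ref{lem:top}, and let $Q=I_n-P$. For $N\in\cN_p$, Jensen's inequality gives $\E N(QG)\le\E N(G)$. So the restriction of $N$ to the range of $Q$ belongs to the class $\cN_p$ of that space. The covariance of $QX$ has operator norm $\lambda=\lambda_{\lfloor p\rfloor+1}$ and trace at most $n\lambda$. By Lemmas \ref{lem:top} and \ref{lem:beta},
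\[
\E N(X)\le\E|PX|+\E N(QX)\lesssim\sigma_p+\sqrt{p\lambda\log(1+n/p)} .
\]
Theorem \ref{thm:beta} gives the first inequality in \eqref{eq:main2}, and Lemma \ref{lem:top} gives the second. This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:psi}]
We have $\sigma_q\lesssim q^{1/\alpha}$ for all $q\ge2$. If $\alpha\ge2$, then \eqref{eq:main1} gives $R_p\lesssim p^{1/\alpha}$, as required.

Let $1\le\alpha<2$ and $L=\log(en)$. By \eqref{eq:known} and \eqref{eq:main2},
\[
R_p\lesssim\min\bigl(p,\ p^{1/\alpha}+\sqrt{pL}\bigr).
\]
Using the first bound for $p\le L$ and the second for $p\ge L$, we get $R_p\lesssim L^{1-1/\alpha}p^{1/\alpha}$.

Finally, suppose that $t^{2-\alpha}\ge L$, and take $p=c_1t^\alpha$ with $c_1$ small. If $p\ge2$, the second bound gives $R_p\le t/e$, so the probability in question is at most $e^{-p}$. If $p<2$, the claim is trivial for $c$ small enough.
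\end{proof}

\section{The Euclidean norm}\label{sec:norm}

To prove Theorem \ref{thm:norm} we condition on a Gaussian observation of $X$. The conditional law is strongly log-concave, so it stays log-concave under a small tilt by $|x|^2$ of either sign. The conditional expectation of $|X|^2$ is then handled by Theorem \ref{thm:beta}.

\subsection{Strongly log-concave measures}
For a measure $\eta$ with barycenter $b$ and covariance matrix $A$, write $U(\eta)=|b|+\|A\|_{HS}$. Suppose that $\eta$ is $\frac12$-strongly log-concave, so that $A\preceq2I_n$. Theorem \ref{thm:KLS} gives
\begin{equation}\label{eq:var}
\Var_\eta(|x|^2)\le4C_0\bigl(\Tr A^2+\ip{Ab}b\bigr)\lesssim U(\eta)^2 .
\end{equation}
Let $f$ be a polynomial of degree at most $2$, and let $b_s,A_s$ be the barycenter and covariance of the probability measure proportional to $e^{sf}\eta$. Their derivatives at $s=0$ are the covariances of $f$ with $x$ and with $(x-b)(x-b)^T$. For a unit vector $\theta$ and a symmetric matrix $H$ with $\|H\|_{HS}=1$, the Poincar\'e inequality gives
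\[
\Var_\eta\ip x\theta\le2,\qquad\Var_\eta\ip{H(x-b)}{x-b}\le8\Tr(HAH)\le16 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:deriv}
|b_0'|+\|A_0'\|_{HS}\lesssim\sqrt{\Var_\eta(f)} .
\end{equation}
We now integrate a variance bound along Gaussian tilts, a method used for lower deviations in \cite{BrM}.

\begin{lem}\label{lem:strong}
If $\eta$ is $1$-strongly log-concave and $m=\int|x|^2d\eta$, then for $p\ge2$,
\[
\bigl\||x|^2-m\bigr\|_{L^p(\eta)}\lesssim U(\eta)^2+p .
\]
\end{lem}

\begin{proof}
For $|s|\le\frac14$, the probability measure $\eta_s\propto e^{s|x|^2}\eta$ is $\frac12$-strongly log-concave. By \eqref{eq:var} and \eqref{eq:deriv}, the Lipschitz function $s\mapsto U(\eta_s)$ satisfies $|\frac d{ds}U(\eta_s)|\lesssim U(\eta_s)$ almost everywhere. Gr\"onwall's lemma gives $U(\eta_s)\lesssim U(\eta)$.

The function $s\mapsto\log\int e^{s(|x|^2-m)}d\eta$ vanishes at $0$ together with its derivative. Its second derivative is $\Var_{\eta_s}(|x|^2)\lesssim U(\eta)^2$. Hence $\int e^{\pm(|x|^2-m)/4}d\eta\le e^{CU(\eta)^2}$, and the lemma follows by integrating the resulting tail bound.
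\end{proof}

\subsection{Gaussian observations}
Let $X$ be centered and log-concave. Put $v=\|\Sigma\|_{op}\Tr\Sigma$ and $Y=X+G$. Given $Y=y$, the law of $X$ is the $1$-strongly log-concave measure
\[
\mu_y\propto e^{\ip yx-|x|^2/2}\mu .
\]
Set $U(y)=U(\mu_y)$ and $\Psi(y)=\int|x|^2d\mu_y$. By \eqref{eq:deriv} with linear $f$, and by \eqref{eq:var},
\begin{equation}\label{eq:lip}
U\text{ is $C$-Lipschitz},\qquad|\nabla\Psi(y)|=|\Cov_{\mu_y}(|x|^2,x)|\lesssim U(y).
\end{equation}
The first half of the next proof is the known contraction of variance through a Gaussian channel under a Poincar\'e inequality; see \cite{KO}.

\begin{lem}\label{lem:U}
We have $\E U(Y)^2\lesssim v$.
\end{lem}

\begin{proof}
Let $Y'=X+G'$ be a second observation with independent noise, and let $\widehat X=\E[X\mid Y,Y']$. Its $i$-th coordinate is a Lipschitz function $\varphi(Y,Y')$. Put $\bar\varphi(x)=\E\varphi(x+G,x+G')$. Gaussian integration by parts gives $\nabla\bar\varphi(x)=\E[(G+G')\varphi(x+G,x+G')]$, whence $\E|\nabla\bar\varphi(X)|^2\le2\E\widehat X_i^2$. By Theorem \ref{thm:KLS},
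\[
\E\widehat X_i^2=\E[X_i\bar\varphi(X)]\le\bigl(\Sigma_{ii}\cdot2C_0\|\Sigma\|_{op}\,\E\widehat X_i^2\bigr)^{1/2}.
\]
Thus $\E\widehat X_i^2\le2C_0\|\Sigma\|_{op}\Sigma_{ii}$, and $\E|\widehat X|^2\le2C_0v$.

Let $b$ and $A$ be the barycenter and covariance of $\mu_Y$. Since $b=\E[\widehat X\mid Y]$, we have $\E|b|^2\le\E|\widehat X|^2$. Given $Y$, the vector $Y'-b$ is centered with covariance $A+I_n\preceq2I_n$. Therefore
\[
\Tr A^2=\E\bigl[\ip X{A(Y'-b)}\bigm|Y\bigr]=\E\bigl[\ip{\widehat X}{A(Y'-b)}\bigm|Y\bigr]\le\E\bigl[|\widehat X|^2\bigm|Y\bigr]^{1/2}(2\Tr A^2)^{1/2}.
\]
It follows that $\E\Tr A^2\le2\E|\widehat X|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:norm}}
Since $\log(1+x)\le\sqrt x$, Theorem \ref{thm:beta} and Lemma \ref{lem:beta} give $R_{2p}^2\lesssim\sigma_p^2+\sqrt{pv}$. Scale $X$ so that $\sigma_p^2+\sqrt{p v}=p$. Then $R_{2p}(X)\lesssim\sqrt p$ and $v\le p$, and we must bound the left-hand side of \eqref{eq:norm1} by $Cp$.

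Conditioning on $X$ and using Gaussian concentration, we see that $R_{2p}(Y)\le R_{2p}(X)+C\sqrt p\lesssim\sqrt p$. By Theorem \ref{thm:KLS}, $\Var\Psi(Y)\le\Var|X|^2\lesssim v$. In view of Lemma \ref{lem:U}, for a large enough $C$ the closed set
\[
S=\{y:\ U(y)\le C\sqrt p,\ \ |\Psi(y)-\Tr\Sigma|\le C\sqrt p\}
\]
contains $Y$ with probability at least $\frac12$. Let $\delta=d(Y,S)$. As $\delta$ vanishes with probability at least $\frac12$, we have $\E\delta\le\sqrt2\,\|\delta-\E\delta\|_2$. Hence $\|\delta\|_{2p}\lesssim R_{2p}(Y)\lesssim\sqrt p$.

Applying \eqref{eq:lip} along the segment from $Y$ to a nearest point of $S$, we find
\[
U(Y)\lesssim\sqrt p+\delta,\qquad|\Psi(Y)-\Tr\Sigma|\lesssim p+\delta^2 .
\]
Lemma \ref{lem:strong}, used conditionally on $Y$, now gives
\[
\bigl\||X|^2-\Tr\Sigma\bigr\|_p\le\bigl\||X|^2-\Psi(Y)\bigr\|_p+\bigl\|\Psi(Y)-\Tr\Sigma\bigr\|_p\lesssim p+\|\delta^2\|_p\lesssim p .
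\]
This proves \eqref{eq:norm1}.

For \eqref{eq:norm2}, let $P$ be as in Lemma \ref{lem:top}. Put $X'=X-PX$ and $\tau=\E|X'|^2$. By that lemma and \eqref{eq:norm1} applied to $X'$,
\[
\bigl\||X|-|X'|\bigr\|_p\le10\sigma_p,\qquad\bigl\||X'|^2-\tau\bigr\|_p\lesssim\sigma_p\sqrt\tau+\sigma_p^2 .
\]
If $\sqrt\tau\ge\sigma_p$, use the inequality $\bigl||X'|-\sqrt\tau\bigr|\le\bigl||X'|^2-\tau\bigr|/\sqrt\tau$. Otherwise use $\bigl||X'|-\sqrt\tau\bigr|\le\bigl||X'|^2-\tau\bigr|^{1/2}$. In both cases $\bigl\||X|-\sqrt\tau\bigr\|_p\lesssim\sigma_p$, and replacing $\sqrt\tau$ by $\E|X|$ costs a factor $2$. \qed

\end{document}
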